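\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\oO}{\mathcal O}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\even}{\mathrm{even}}

\title[Symplectic fillings and lines]{Symplectic fillings and lines on homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study symplectically aspherical fillings of the unit cotangent bundle of $L$, where $L$ is $\CP^n$ or $\HP^n$ with $n\geq 2$, the octonionic plane, or the full flag manifold of a compact semisimple group with no factor of rank one. We prove that every such filling is simply connected and has the integral cohomology ring of $L$. For $L=\CP^n$ every such filling is a disc bundle over $\CP^n$, and it is diffeomorphic to the cotangent disc bundle when $n$ is odd or $n=2$.
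\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
A basic problem of contact topology is to decide how much of a symplectic filling is determined by its boundary. In high dimensions the subject starts with the theorem of Eliashberg, Floer and McDuff \cite{McD91}, which says that a symplectically aspherical filling of the standard contact sphere is diffeomorphic to a ball. Oancea--Viterbo \cite{OV} and Barth--Geiges--Zehmisch \cite{BGZ} extended this to boundaries of subcritical Stein domains.

The first examples beyond the subcritical range are the unit cotangent bundles $S^*L$ of closed manifolds, and here the problem is whether every filling looks like the disc bundle $D^*L$. For surfaces we refer to \cite{McD90}, \cite{Wendl}, \cite{LMY}, \cite{SV}. In higher dimensions there are uniqueness theorems for tori and related products \cite{BGM}, \cite{GKZ}, and for odd-dimensional spheres \cite{KZ}, \cite{KO1}, \cite{KO2}.

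For projective spaces and flag manifolds, the closest earlier result that we know of is due to Zhou \cite{Zhou}. The symplectic cohomology of $T^*L$ can be made to vanish by twisting with a suitable degree two class \cite{Ritter}, \cite{AFO}. Zhou transfers this vanishing to other exact fillings, and so determines their cohomology with field coefficients. His fillings are required to have vanishing first Chern class, and the twisting class is required to extend over them. For $\HP^n$ and $\OP^2$ there is no degree two class to twist with. The purpose of this paper is to solve the cohomological uniqueness problem for these manifolds over $\zz$, with no assumption on the topology of the filling.

\subsection{Cohomology of fillings}
Throughout the paper $L$ is one of the manifolds
\begin{equation}\label{list}
\CP^n\ \ (n\geq 2),\qquad \HP^n\ \ (n\geq 2),\qquad \OP^2,\qquad K/T.
\end{equation}
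In the last case $K$ is a nontrivial compact connected semisimple Lie group with no simple factor of rank one, and $T$ is a maximal torus. We give $S^*L$ its standard contact structure. By a \emph{filling} we mean a compact connected symplectic manifold $(W,\omega)$ whose whole boundary is convex and is identified with the contact manifold $S^*L$. It is \emph{symplectically aspherical} if $\omega$ vanishes on $\pi_2(W)$. Liouville fillings, and in particular Stein fillings, have this property.

\begin{thm}\label{main1}
Let $L$ be as in \eqref{list} and let $W$ be a symplectically aspherical filling of $S^*L$. Then $W$ is simply connected, and there is an isomorphism of graded rings
$$H^*(L;\zz)\cong H^*(W;\zz)$$
under which restriction to $\partial W$ becomes pullback along $S^*L\to L$.
\end{thm}

Blowing up a point of $D^*L$ shows that some hypothesis on $\omega$ is necessary.

\subsection{Diffeomorphism type}
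For complex projective spaces we can say more.

\begin{thm}\label{main2}
Let $n\geq 2$ and let $W$ be a symplectically aspherical filling of $S^*\CP^n$.
\begin{enumerate}
\item $W$ is diffeomorphic to the disc bundle of a real vector bundle over $\CP^n$ of rank $2n$ and Euler number $\pm(n+1)$.
\item If $n$ is odd or $n=2$, then $W$ is diffeomorphic to $D^*\CP^n$.
\end{enumerate}
\end{thm}

\subsection{Lines and quantum relations}
Each $T^*L$ is the complement of a divisor $Z$ in a homogeneous projective variety $X$. We replace $D^*L\subset X$ by $W$ and obtain a closed symplectic manifold $M\supset Z$. The lines of $X$ persist in $M$ as a compact moduli space of holomorphic spheres of minimal area. Capping a filling and sweeping it out by such spheres is the method of Gromov \cite{Gromov} and McDuff \cite{McD90}, \cite{McD91}. Caps given by a divisor are used in \cite{GN}, \cite{KO1}, and the compactifications of rank one are discussed in \cite{Biran}, \cite{Audin}.

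In the subcritical case the spheres push all of the homology of $W$ into the boundary. That is impossible here, because the zero section has nonzero self-intersection. We use instead a relation $\sum a_jb_j=0$ in $H^*(M)$ whose quantum correction from lines is $\pm q$. Proposition \ref{generation} turns one such relation into a set of generators for $H^*(W)$ over every field. Most of the work is then to construct the classes $a_j,b_j$, and to prove the relation, on the unknown manifold $M$. Both are done with the same moduli space. No virtual fundamental classes and no Floer theory are needed.

\subsection{Further questions}
We do not determine the diffeomorphism type of fillings of $S^*\CP^n$ for even $n\geq 4$. The proof of Theorem \ref{main2} leaves one integer undetermined, namely the top Pontryagin class of $W$. For the other manifolds in \eqref{list} we determine the cohomology ring but not the homotopy type. We make no claim about uniqueness up to symplectic deformation. It would also be interesting to treat partial flag manifolds.

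\subsection{Outline}
In \S\ref{sec:prelim} we construct $M$ and its moduli spaces of lines. The criterion for generating $H^*(W)$ is proved in \S\ref{sec:universal}. We verify it for projective spaces in \S\ref{sec:proj} and for flag manifolds in \S\ref{sec:flag}, which proves Theorem \ref{main1}. Theorem \ref{main2} is proved in \S\ref{sec:diffeo}.

\subsection{Set-up}
Cohomology has integer coefficients unless a field $\ff$ is indicated, and all degrees are real degrees.

We put $m=\dim_{\mathbb R}L$. This is an even number, and $m\geq 4$.

For a proper map $f$ of oriented manifolds, $f_!$ is the push-forward in cohomology. It satisfies the projection formula, and it commutes with restriction to open subsets and to submanifolds transverse to $f$.

The small quantum product is denoted by $\star$. It is used only on homogeneous varieties.

\section{Preliminaries}\label{sec:prelim}

\subsection{Homogeneous compactifications}\label{sec:models}
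Write $L$ as a homogeneous space of a simply connected compact group $K$, with complexification $G$. The complexification of $L$ is the open $G$-orbit $X\setminus Z$ in the following rational homogeneous variety $X$ of complex dimension $m$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|c|c}
$L$ & $K$ & $X$ & $Z$ & $r$\\ \hline
$\CP^n$ & $SU(n+1)$ & $\pp^n\times(\pp^n)^\vee$ & incidence divisor & $n+1$\\
$\HP^n$ & $Sp(n+1)$ & $Gr(2,2n+2)$ & isotropic planes & $2n+2$\\
$\OP^2$ & $F_4$ & $E_6/P_1$ & $F_4/P_4$ & $12$\\
$K/T$ & $K$ & $G/B\times G/B$ & non-opposite pairs & $2$
\end{tabular}
\end{center}
In the first three rows $Z$ is a smooth homogeneous hyperplane section in the minimal embedding of $X$, and all $K$-orbits other than $L$ and $Z$ are real hypersurfaces; see \cite{Akhiezer}. In the last row $Z$ is a reduced divisor, in the class given by the sum of the fundamental weights on each factor. In every case $Z$ is connected and is paved by affine spaces.

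Let $h=[Z]$. A \emph{line} is a rational curve $\ell\subset X$ with $h\cdot\ell=1$. The last column gives $r=c_1(X)\cdot\ell$.

Let $s$ be the section of $\oO(Z)$ defining $Z$. Choose a $K$-invariant Hermitian metric on $\oO(Z)$ with positive curvature form $\omega$, taking a product metric in the last row. On $X\setminus Z$ put
$$\varphi=-\log|s|^2,\qquad \lambda=-\tfrac{1}{4\pi}\,d\varphi\circ J .$$
Then $d\lambda=\omega$, and the Liouville field $\zeta$ of $\lambda$ is a positive multiple of the gradient of $\varphi$.

\begin{lem}\label{model}
The critical set of $\varphi$ is a Lagrangian $K$-orbit $L$. Every level set $\Sigma=\{\varphi=c\}$ with $c>\min\varphi$ is contactomorphic to $S^*L$, in such a way that its inclusion in $X\setminus Z$ is homotopic to the bundle projection.
\end{lem}
\begin{proof}
The function $\varphi$ attains a minimum. The form $\lambda$ vanishes at all points of a critical orbit, so such an orbit is isotropic. In the first three rows this excludes the hypersurface orbits and leaves only $L$. In the last row $(X,\omega)$ is the product of a coadjoint orbit and its negative, with moment map $(y,y')\mapsto y+y'$. Since $K$ is semisimple the moment map is unique, so on $X\setminus Z$ it is given up to sign by contraction with $\lambda$. Hence the critical set is the zero set of the moment map. This is a single orbit, and $\pr_1$ maps it diffeomorphically onto $G/B=K/T$.

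The linearization $A$ of $\zeta$ at a point of $L$ kills $TL$ and satisfies $\omega(A\cdot,\cdot)+\omega(\cdot,A\cdot)=\omega$. It therefore induces the identity on the normal space. In a Weinstein neighbourhood with fibre coordinate $p$ this gives $\zeta(|p|^2)=2|p|^2+O(|p|^3)$. So all convex combinations of $\zeta$ and the canonical Liouville field are transverse to small sphere bundles. By Gray's theorem $\lambda$ induces the standard contact structure on them. The flow of $\zeta$ identifies a small sphere bundle with $\Sigma$.
\end{proof}

Fix $c$, identify $\Sigma$ with $S^*L$, and let $N=Z\cup\{\varphi\geq c\}$. The gradient flow shrinks $N$ into any neighbourhood of $Z$, so $H^*(N)=H^*(Z)$ is free and concentrated in even degrees. Also $N\simeq X\setminus L$, and $L$ has codimension $m\geq 4$. Hence $N$ is simply connected and $H_2(N)=H_2(X)$.

The manifold $\Sigma$ is an $S^{m-1}$-bundle over $L$, so it is simply connected. The Gysin sequence shows that, with any coefficients,
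\begin{equation}\label{gysin}
H^*(L)\longrightarrow H^{\even}(\Sigma)\ \text{ is onto, and is bijective in degrees less than }m.
\end{equation}
It also gives $H^m(\Sigma;\zz)=\zz/\chi(L)\neq 0$.

\subsection{Capping a filling}
Let $W$ be a symplectically aspherical filling. After attaching a piece of the symplectization and rescaling, we may assume that the contact form on $\partial W$ is $\lambda|_\Sigma$. Then
$$M=W\cup_\Sigma N$$
is a closed symplectic manifold of dimension $2m$. We write $i\colon Z\to M$ for the inclusion. The bundle $\oO(Z)$ is trivialized by $s$ away from $Z$, so it extends to $M$. We again denote its first Chern class by $h$.

With any coefficients, define the ideals
$$I=\ker\big(H^*(M)\to H^*(W)\big),\qquad V=\ker\big(i^*\colon H^*(M)\to H^*(N)\big).$$
The ideal $I$ is the image of $H^*(N,\Sigma)\cong H_{2m-*}(N)$. It is concentrated in even degrees, it contains $h$, and $I\cdot V=0$. Over a field, $V$ is the orthogonal complement of $I$ for the Poincar\'e pairing.

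\begin{lem}\label{area}
For every spherical class $A\in H_2(M)$ we have $\omega(A)=h\cdot A$.
\end{lem}
\begin{proof}
Make a representing sphere transverse to $\Sigma$, cut it along $\Sigma$, and fill in the resulting circles by discs in the simply connected manifold $\Sigma$. This writes $A$ as a sum of spherical classes in $W$ and in $N$. Both sides vanish on the former, and they agree on the latter because $N\subset X$.
\end{proof}

\subsection{Moduli spaces of lines}\label{sec:moduli}
Choose a compatible almost complex structure $J$ on $M$ which is the complex structure of $X$ on the closure of a neighbourhood $O\subset N$ of $Z$, and is generic elsewhere. The bundle $\oO(Z)$ has $J$-holomorphic transition functions. Hence its pullback to any $J$-holomorphic curve is a holomorphic line bundle, with holomorphic section $s$. The same holds for each irreducible component of $Z$. In particular, by Lemma \ref{area},
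\begin{equation}\label{dichotomy}
\text{a $J$-sphere of area one lies in $Z$ or meets $Z$ in exactly one point.}
\end{equation}

Let $S\subset H_2(X)=H_2(N)$ be a nonempty set of classes of lines. We call $S$ \emph{admissible} if no class of a line outside $S$ has the same image in $H_2(M)$ as an element of $S$. For admissible $S$, let $\cM$ be the space of unparametrized $J$-holomorphic spheres in $M$ whose class lies in the image of $S$.

\begin{lem}\label{moduli}
The space $\cM$ is a closed oriented manifold of dimension $2(m+r-3)$. Its open subset of curves contained in $O$ is the complex manifold of lines of $X$ which lie in $O$ and have class in $S$.
\end{lem}
\begin{proof}
By Lemma \ref{area}, one is the least positive area of a sphere. So the curves in $\cM$ are simple, no bubbling occurs, and $\cM$ is compact. A curve contained in $\overline O$ is a line of $X$. Its class lies in $S$ by admissibility, and it is regular because $TX$ is globally generated. All other curves have injective points outside $\overline O$, so they are regular for generic $J$. See \cite[Chapters 3 and 5]{MS}.
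\end{proof}

We denote the universal curve and its evaluation map by
$$\pi\colon\cU\to\cM,\qquad e\colon\cU\to M.$$
The map $\pi$ is an oriented $S^2$-bundle, and $e_!$ lowers degrees by $2r-4$. The whole construction applies to $M=X$ with its own complex structure. We refer to that case as \emph{the model}.

\section{Cohomology of the universal line}\label{sec:universal}

In this section we fix an admissible set $S$.

\subsection{Integration over lines}
The class $\xi=e^*h$ has degree one on the fibres of $\pi$. By the Leray--Hirsch theorem $H^*(\cU)$ is free over $H^*(\cM)$ with basis $1,\xi$. We suppress $\pi^*$ from the notation, and write
$$\xi^2=\gamma_1\xi-\gamma_2\quad\text{with }\gamma_j\in H^{2j}(\cM),\qquad \bar\xi=\gamma_1-\xi.$$
For $a\in H^*(M)$ put $\delta a=\pi_!e^*a$. Then
\begin{equation}\label{expand}
e^*a=a_0+\xi\,\delta a\qquad\text{for some }a_0\in H^*(\cM).
\end{equation}
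For example $\delta h=1$ and $\delta(h^2)=\gamma_1$.

\begin{lem}\label{leibniz}
The following hold in $H^*(\cU)$, with any coefficients.
\begin{enumerate}
\item For classes $a,b$ of even degree,
$$\delta(ab)=e^*a\;\delta b+e^*b\;\delta a+(\bar\xi-\xi)\,\delta a\,\delta b.$$
\item If $hv=0$, then $e^*v=-\bar\xi\,\delta v$.
\end{enumerate}
\end{lem}
\begin{proof}
Multiplying the expansions \eqref{expand} gives $\delta(ab)=a_0\,\delta b+b_0\,\delta a+\gamma_1\,\delta a\,\delta b$. Substitute $a_0=e^*a-\xi\,\delta a$ and $b_0=e^*b-\xi\,\delta b$ to get (1). For (2), the coefficient of $\xi$ in $\xi\, e^*v=0$ is $v_0+\gamma_1\delta v$. Hence $e^*v=(\xi-\gamma_1)\delta v$.
\end{proof}

We will also use the following consequence of the projection formula:
\begin{equation}\label{rule}
e_!\colon H^{2r-4}(\cU)\to H^0(M)=\zz\ \text{ kills every multiple of $e^*a$ with $\deg a>0$.}
\end{equation}

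\subsection{A generation criterion}
\begin{defn}
A \emph{quadratic relation} is an identity $\sum_j a_jb_j=0$ in $H^{2r}(M)$, where the $a_j$ and $b_j$ are homogeneous of positive even degree. Its \emph{index} is the integer
$$\sum_j e_!(\delta a_j\,\delta b_j).$$
\end{defn}

Since $e_!(\delta a\,\delta b)=\int_\cM\delta a\,\delta b\,\delta(\pt)$, the index is the contribution of lines to the quantum product $\sum a_j\star b_j$. We need this interpretation only in the model.

\begin{prop}\label{generation}
Suppose that $M$ has a quadratic relation $\sum a_jb_j=0$ of index $\pm1$.
\begin{enumerate}
\item The filling $W$ is simply connected.
\item Let $\ff$ be a field and let $R\subset H^{\even}(M;\ff)$ be a graded unital subalgebra which contains $I$ and maps onto $H^{\even}(\Sigma;\ff)$. Assume that all $a_j$ and $b_j$ lie in the ideal of $H^*(M;\ff)$ generated by $R^{>0}$. Then $R=H^*(M;\ff)$ and $R/I=H^*(W;\ff)$.
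\end{enumerate}
\end{prop}
\begin{proof}
(1) Since $N$ and $\Sigma$ are simply connected, $\pi_1(W)=\pi_1(M)$. The universal cover $\widetilde M$ contains one copy of $Z$ for each element of this group. Fix one copy $Z_0$. By \eqref{dichotomy}, each curve of $\cM$ has a unique lift meeting $Z_0$, and this lift meets no other copy. In a continuous local family of lifts, meeting a given copy is a closed condition, and locally only finitely many copies occur. So the copy which is met is locally constant, and the chosen lifts form a continuous lift $\tilde e\colon\cU\to\widetilde M$ of $e$.

If $\pi_1(M)\neq 1$, then $\tilde e$ misses a point. In that case $e$ factors through a connected noncompact $2m$-manifold, so it is zero on $H_{2m}(\cU)$. Equivalently, $e_!$ is zero on $H^{2r-4}(\cU)$. This contradicts the assumption on the index.

(2) We work over $\ff$. The exact sequence of the pair $(N,\Sigma)$ embeds $H^*(N)/i^*I$ in $H^{\even}(\Sigma)$. Hence $i^*R=H^*(N)$, that is,
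\begin{equation}\label{sum}
H^*(M)=R+V.
\end{equation}

Suppose that $R\neq H^*(M)$. The orthogonal complement $R^\perp$ is then a nonzero graded $R$-submodule of $I^\perp=V$. Take a nonzero $v\in R^\perp$ of maximal degree. Then $R^{>0}v=0$, so $a_jv=b_jv=hv=0$.

Put $\Theta=\sum\delta a_j\,\delta b_j$. Applying Lemma \ref{leibniz}(1) to the relation gives
$$(\xi-\bar\xi)\,\Theta=\sum_j\big(e^*a_j\;\delta b_j+e^*b_j\;\delta a_j\big).$$
Multiplication by $e^*v$ kills the right side and kills $\xi$. Therefore $\bar\xi\,\Theta\,e^*v=0$. For any $v'\in V$, Lemma \ref{leibniz}(2) now gives
$$\Theta\,e^*(vv')=-\bar\xi\,\Theta\,e^*v\;\delta v'=0.$$
Since $e_!\Theta=\pm1$, it follows that $vv'=0$. Thus $v$ is orthogonal to both $R$ and $V$. By \eqref{sum} this contradicts Poincar\'e duality. So $R=H^*(M)$.

Finally, $i^*$ is surjective, so its dual $H^*(M,W)\to H^*(M)$ is injective. The exact sequence of the pair $(M,W)$ shows that $H^*(M)\to H^*(W)$ is surjective.
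\end{proof}

\subsection{Integer coefficients}
\begin{lem}\label{integral}
Assume the following.
\begin{enumerate}
\item[(a)] For every field $\ff$, the algebra $H^*(W;\ff)$ is generated by classes of even degree less than $m$.
\item[(b)] The image of $H^*(W;\zz)\to H^*(\Sigma;\zz)$ contains the image of $H^*(L;\zz)$.
\item[(c)] There is a surjective graded ring map $\psi\colon H^*(L;\qq)\to H^*(W;\qq)$ which commutes with the maps to $H^*(\Sigma;\qq)$.
\end{enumerate}
Then $\psi$ restricts to an isomorphism $H^*(L;\zz)\cong H^*(W;\zz)$ which commutes with the maps to $H^*(\Sigma;\zz)$.
\end{lem}
\begin{proof}
By (a) and universal coefficients, $H^*(W;\zz)$ is free, is concentrated in even degrees, and is generated as a ring in degrees less than $m$. The same is true of $H^*(L;\zz)$, by Poincar\'e duality.

Let $k<m$ be even. By (b) and \eqref{gysin}, $H^k(W;\zz)$ surjects onto $H^k(\Sigma;\zz)=H^k(L;\zz)$. By (c) its rank is at most that of $H^k(L;\zz)$, so this surjection is bijective. Hence $\psi$ identifies the integral lattices in degrees less than $m$. It follows that $\psi$ maps $H^*(L;\zz)$ onto $H^*(W;\zz)$, compatibly with the maps to $H^*(\Sigma;\zz)$. The free group $H^m(W;\zz)$ surjects onto $H^m(\Sigma;\zz)\neq0$, so $\psi$ is injective in degree $m$ as well.
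\end{proof}

\section{Projective spaces}\label{sec:proj}

In this section $L$ is $\CP^n$, $\HP^n$ or $\OP^2$, with $n=2$ in the last case. We write $m=dn$, where $d=2,4,8$ respectively. Then $2r=m+d$, the divisor $Z$ is smooth, and $I=i_!H^*(Z)$.

\subsection{Comparison with the model}
Let $\cM_Z\subset\cM$ be the space of lines contained in $Z$, and let $\cU_Z=\pi^{-1}(\cM_Z)$. Write $\pi_Z\colon\cU_Z\to\cM_Z$ and $e_Z\colon\cU_Z\to Z$ for the restrictions of $\pi$ and $e$, and put $\delta_Z=\pi_{Z!}e_Z^*$. These objects are the same for $M$ as for the model.

\begin{lem}\label{local}
Let $\theta\in H^*(\cM)$ be homogeneous, with restriction $\theta_Z$ to $\cM_Z$.
\begin{enumerate}
\item $i^*e_!(\bar\xi\,\theta)=e_{Z!}(\theta_Z)$.
\item If $\deg\theta<2r-4$ and $g\in H^*(Z)$, then $i^*e_!\big(\delta(i_!g)\,\theta\big)=e_{Z!}(\delta_Zg\;\theta_Z)$.
\end{enumerate}
In particular, if $\theta=\delta a_1\cdots\delta a_k$, these classes depend only on $g$ and on the restrictions $i^*a_j$, and not on the filling.
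\end{lem}
\begin{proof}
The fibrewise holomorphic sections of $e^*\oO(Z)$ form a complex vector bundle $E$ of rank two over $\cM$. Let $F$ be the kernel of the evaluation map $\pi^*E\to e^*\oO(Z)$. It identifies $\cU$ with the bundle of lines in $E$. We have $c_j(E)=\gamma_j$ and $c_1(F)=\bar\xi$.

The section $s$ defines a section of $E$ with zero set $\cM_Z$. This section is transverse to zero. Indeed, near $\cM_Z$ we are in the model, where transversality follows from $H^1(\ell,TZ|_\ell)=0$ for lines $\ell$ in the homogeneous variety $Z$. Hence $e$ is transverse to $Z$, and
$$D=e^{-1}(Z)=\{s\in F\}$$
is the blow-up of $\cM$ along $\cM_Z$. Its exceptional divisor is $\cU_Z$, of class $\bar\xi|_D$. Denote the natural maps by $p\colon D\to\cM$, $f\colon D\to Z$ and $\iota\colon\cU_Z\to D$. By base change,
$$i^*e_!(\bar\xi\,\theta)=f_!(\iota_!1\cdot p^*\theta)=e_{Z!}(\theta_Z),$$
which is (1).

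The centre of the blow-up has complex codimension two, so every $x\in H^*(D)$ has the form $p^*y+\iota_!\pi_Z^*z$. Here $y=p_!x$. Also $z=-\pi_{Z!}\iota^*x$, because the normal bundle of $\cU_Z$ has degree $-1$ on the fibres of $\pi_Z$. Thus
$$p^*p_!x=x+\iota_!\pi_Z^*\pi_{Z!}\iota^*x.$$
By base change $\delta(i_!g)=p_!f^*g$. Taking $x=f^*g$, we obtain
$$i^*e_!\big(\delta(i_!g)\,\theta\big)=g\cdot f_!p^*\theta+e_{Z!}(\delta_Zg\;\theta_Z).$$
The class $f_!p^*\theta$ has negative degree, so (2) follows. The last assertion holds because $\delta a$ restricts to $\delta_Z(i^*a)$.
\end{proof}

\subsection{The case of $\CP^n$}\label{sec:CP}
Let $h_1,h_2$ be the hyperplane classes of the two factors of $X$, so that $h=h_1+h_2$. Let $\ell_1,\ell_2$ be the dual classes of lines. The class $h_1$ restricts to a generator of $H^2(L)$.

\begin{prop}\label{CP}
There is a class $u\in H^2(M)$ with $i^*u=h_1|_Z$. It satisfies
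$$u^{n+1}=(h-u)^{n+1}=0.$$
The set $\{\ell_1\}$ is admissible, and for it the quadratic relation $u^n\cdot u=0$ has index $1$.
\end{prop}
\begin{proof}
Start with the admissible set $\{\ell_1,\ell_2\}$ and put
$$u=e_!\,\delta\big(i_!(h_2^n|_Z)\big).$$
In the model $i_!(h_2^n|_Z)=h_1h_2^n$. The lines of class $\ell_2$ contribute $h_1$ to $u$. Those of class $\ell_1$ contribute $h_2^n\cdot e_!1$, which is zero since $n\geq2$. By Lemma \ref{local}(2) we have $i^*u=h_1|_Z$ for every filling. In particular $\ell_1$ and $\ell_2$ are not homologous in $M$, so $\{\ell_1\}$ and $\{\ell_2\}$ are admissible.

For either of these sets, \eqref{rule} gives $e_!\bar\xi^{\,n-1}=e_!\big(\bar\xi\,\delta(h^2)^{n-2}\big)$. By Lemma \ref{local}(1) this number can be computed in the model. There a fibre of $e$ is the space $\pp^{n-1}$ of lines through a point, and $\bar\xi$ restricts to its hyperplane class. Hence
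\begin{equation}\label{degreeone}
e_!\bar\xi^{\,n-1}=1.
\end{equation}
By the projection formula, $e^*$ is injective.

Take $S=\{\ell_2\}$. Then $\delta u=0$, so $\delta(u^{n+1})=0$ by Lemma \ref{leibniz}(1). Also $u^{n+1}\in V$, because $h_1^{n+1}=0$. Lemma \ref{leibniz}(2) gives $e^*(u^{n+1})=0$, and so $u^{n+1}=0$. The same argument with $S=\{\ell_1\}$ shows that $(h-u)^{n+1}=0$.

Now keep $S=\{\ell_1\}$, so that $\delta u=1$. By Lemma \ref{leibniz}(1) and induction, $\delta(u^n)\equiv\bar\xi^{\,n-1}$ modulo $e^*u$ and $\xi$. By \eqref{rule} and \eqref{degreeone} the index is $1$.
\end{proof}

\subsection{The cases of $\HP^n$ and $\OP^2$}
Now $d\geq4$, and there is only one class of lines. In the model, $e_!\delta a$ is the coefficient of $q$ in $h\star a$. We first record what we need from quantum Schubert calculus.

\begin{lem}\label{schubert}
In the model there is a class $g_0\in H^*(Z)$ such that
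$$u=e_!\delta(i_!g_0)\in H^d(X),\qquad w=e_!\delta[\ell]\in H^{m-d}(X)$$
have the following properties.
\begin{enumerate}
\item $u$ restricts to a generator of $H^d(L)$, and $w\equiv u^{n-1}$ modulo $h$.
\item $QH^*(X;\qq)/(h)=\qq[u,q]/(u^{n+1}-\epsilon q)$ for a sign $\epsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X=Gr(2,2n+2)$. By the quantum Pieri rule \cite{Bertram}, the coefficient of $q$ in $h\star\sigma_{2n,k+1}$ is $\sigma_k$. By the Lefschetz theorem $\sigma_{2n,3}=i_!g_0$ for some $g_0$. Then $u=\sigma_2$ and $w=\sigma_{2n-2}$. Let $p_k$ be the complete symmetric polynomial of degree $k$ in two variables, written in terms of $h=p_1$ and $u=p_2$. Then $\sigma_k=p_k$ for $k\leq 2n$, and by \cite{ST}
$$QH^*(X)=\zz[h,u,q]/(p_{2n+1},\,p_{2n+2}+q).$$
Modulo $h$ we have $p_{2k+1}\equiv0$ and $p_{2k}\equiv u^k$. This gives (2) and the congruence in (1).

Let $X=E_6/P_1$. We use the following facts from \cite{CMP}. There are two Schubert classes in $H^8(X)$, and their sum is $h^4$. The coefficient of $q$ in $h\star[\ell]$ is one of them, say $\sigma$. Finally,
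$$QH^*(X;\qq)=\qq[h,\sigma,q]/(f_9,\,f_{12}-q),$$
where $f_9\equiv0$ and $f_{12}\equiv\pm\sigma^3$ modulo $h$. We take for $g_0$ the class of a line in $Z$, so that $u=w=\sigma$.

In both cases $H^d(X)$ is spanned by $u$ and a power of $h$. It surjects onto $H^d(X\setminus Z)=H^d(L)$, since $Z$ has no odd cohomology. Hence $u$ restricts to a generator.
\end{proof}

For an arbitrary filling we define $u,w\in H^*(M)$ by the same formulas, with $\ell$ a line in $Z$. By Lemma \ref{local}(2), the restrictions $i^*u$ and $i^*w$ are the same as in the model.

\begin{prop}\label{HP}
There is a class $g\in H^{2r-4}(Z)$ such that
\begin{equation}\label{relationH}
(wu)\cdot u-h\cdot i_!g=0
\end{equation}
is a quadratic relation of index $\pm1$ in $H^*(M)$.
\end{prop}
\begin{proof}
Let $e_1,e_2$ be the two evaluation maps on $\cU\times_\cM\cU$, and put $\xi_j=e_j^*h$. By \eqref{expand},
$$e_2^*u-e_1^*u=(\xi_2-\xi_1)\,\delta u.$$
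In $H^*(M)$ we have $[\ell]\,h=\pt$, and $[\ell]\,u=[\ell]\,h^2=0$ for degree reasons. Squaring the last display and multiplying by $e_1^*[\ell]$ therefore gives
$$e_1^*[\ell]\cdot e_2^*(u^2)=\big(\xi_2^2\,e_1^*[\ell]-2\xi_2\,e_1^*\pt\big)(\delta u)^2.$$
Push this forward by $e_2$. We obtain $wu^2=h^2A-2hB$, where
$$A=e_!\big(\delta[\ell]\,(\delta u)^2\big),\qquad B=e_!\big(\delta(\pt)\,(\delta u)^2\big).$$
Equivalently,
$$wu^2=i_!\big(h\,i^*A-2\,i^*B\big).$$

Both $[\ell]$ and $\pt$ lie in the image of $i_!$, and $(\delta u)^2$ has degree $2d-4<2r-4$. By Lemma \ref{local}(2), the class $h\,i^*A-2\,i^*B$ is the same as in the model. Its degree is $m+d-2>m$. By \eqref{gysin}, the group $H^*(Z)/(h)=H^{\even}(\Sigma)$ vanishes in that degree. So the class equals $hg$ for some $g$, and we choose the same $g$ for $M$ and for the model. This proves \eqref{relationH} in both.

By Lemma \ref{leibniz}(1) and \eqref{rule}, the index of \eqref{relationH} is
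$$\kappa=e_!\big(\bar\xi\,\delta w\,(\delta u)^2\big)-e_!\,\delta(i_!g).$$
The first term is independent of the filling by Lemma \ref{local}(1), and the second by Lemma \ref{local}(2). So we may compute in the model, where
$$(wu)\star u-h\star i_!g=\kappa q.$$
Products of degree less than $2r$ have no quantum corrections. Hence Lemma \ref{schubert}(1) shows that the left side is the $(n+1)$-st quantum power of $u$ modulo $h$. By Lemma \ref{schubert}(2), $\kappa=\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{main1} for projective spaces}
Propositions \ref{CP} and \ref{HP} provide a quadratic relation of index $\pm1$, so $W$ is simply connected by Proposition \ref{generation}(1).

In every case $u|_\Sigma$ is the pullback of a generator of $H^d(L)$. This gives condition (b) of Lemma \ref{integral}. For a field $\ff$ let $R=\ff[u]+I$. It maps onto $H^{\even}(\Sigma;\ff)$ by \eqref{gysin}, and each factor in the quadratic relation is a multiple of $u$ or lies in $I$. By Proposition \ref{generation}(2), $u$ generates $H^*(W;\ff)$. Since $d<m$, this gives (a).

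For (c) it remains to see that $u^{n+1}=0$ in $H^*(W;\qq)$. For $\CP^n$ this is part of Proposition \ref{CP}. In the other cases $w|_W$ is a multiple of $u^{n-1}$, because $u$ generates. Restricting to $\Sigma$ and using Lemma \ref{schubert}(1) shows that $w|_W=u^{n-1}$. Then \eqref{relationH} gives $u^{n+1}|_W=0$. Lemma \ref{integral} completes the proof. \qed

\section{Flag manifolds}\label{sec:flag}

Now $L=K/T$ and $X=G/B\times G/B$. Let $x_j\in H^2(X)$ be the classes of the fundamental weights on the first factor. The divisor $Z$ has one component $Z_j$ for each $j$, and $[Z_j]=x_j+y_j$, where the $y_j$ are the classes of the fundamental weights on the second factor, suitably numbered. Let $\{\ell_j,\ell_j'\}$ be the basis of $H_2(X)$ dual to $\{x_j,y_j\}$. These are the classes of lines, and the lines in each class are the fibres of a $\pp^1$-bundle structure on $X$.

The divisor $Z$ is singular, so Lemma \ref{local} does not apply. Its place is taken by the fact that $Z$ has more than one component.

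\subsection{Separating the two factors}
The classes $[Z_j]$ extend to $M$, so each set $\{\ell_k,\ell_k'\}$ is admissible.

\begin{lem}\label{localflag}
Let $S\subset\{\ell_k,\ell_k'\}$ be admissible and let $j\neq k$. Then $e$ has degree $|S|$. If $a\in H^*(M)$ and $a'\in H^*(X)$ agree on $N$, then $e_!\delta a$ and the class $e_!\delta a'$ of the model agree on $Z_j$.
\end{lem}
\begin{proof}
The bundle $\oO(Z_j)$ has degree zero on the curves of $\cM$, so a curve which meets $Z_j$ lies in $Z_j$. By compactness there is an open neighbourhood $O_j$ of $Z_j$ such that every curve meeting $O_j$ lies in $O$, both in $M$ and in the model. By Lemma \ref{moduli}, the curves meeting $O_j$ are the same in the two cases. Both assertions follow by restriction to $O_j$.
\end{proof}

\begin{lem}\label{separate}
Each of the sets $\{\ell_j\}$ and $\{\ell_j'\}$ is admissible.
\end{lem}
\begin{proof}
Choose $k\neq j$ and take $S=\{\ell_k,\ell_k'\}$. Multiply the class of $Z_k$ in $H^2(N,\Sigma)$ by $x_j|_N$, and let $a\in H^4(M)$ be the image of the product. It agrees on $N$ with $a'=(x_k+y_k)x_j$. In the model each of the two families of lines contributes $x_j$ to $e_!\delta a'$. By Lemma \ref{localflag}, the class $e_!\delta a\in H^2(M)$ restricts to $2x_j$ on $Z_j$.

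We claim that $Z_j$ contains lines of both classes $\ell_j$ and $\ell_j'$. It meets a fibre of $\pr_2$ in a translate of the Schubert divisor $\overline{Bw_0s_jB}/B$. This contains the Schubert curve of class $\ell_j$ unless $w_0s_j$ fixes the fundamental weight $\varpi_j$. In that case $\varpi_j-\alpha_j$ would be antidominant, which is false because $\alpha_j$ has a neighbour in the Dynkin diagram. The argument for $\ell_j'$ is symmetric.

So $e_!\delta a$ has degree $2$ on $\ell_j$ and degree $0$ on $\ell_j'$. Hence these classes are not homologous in $M$.
\end{proof}

\subsection{Extending classes and relations}
\begin{prop}\label{flag}
\hfill
\begin{enumerate}
\item For every $a\in H^*(G/B)$ there is a class $\tilde a\in H^*(M)$ which agrees with $\pr_1^*a$ on $N$.
\item Let $\tilde x_j$ be such extensions of the $x_j$. Every integral polynomial relation among the $x_j$ in $H^*(X)$ holds among the $\tilde x_j$ in $H^*(M)$.
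\item For a suitable $k$ and $S=\{\ell_k\}$, there is a quadratic relation of index $1$ whose factors are integer multiples of the $\tilde x_j$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2) take $S=\{\ell_k'\}$, for any $k$. By Lemma \ref{localflag}, $e$ has degree one.

(1) By \eqref{dichotomy}, a curve $C\in\cM$ either meets $Z$ in one point or is a line of class $\ell_k'$ in $Z$. In both cases $\pr_1(C\cap Z)$ is a single point $\phi(C)\in G/B$. The graph of $\phi\colon\cM\to G/B$ is a continuous image of the compact set $e^{-1}(Z)$, so $\phi$ is continuous. Put
$$\tilde a=e_!\,\pi^*\phi^*a.$$
The maps $\phi\circ\pi$ and $\pr_1\circ e$ agree on $e^{-1}(Z)$. If $O'$ is a small enough open neighbourhood of $Z$, they are uniformly close on $e^{-1}(O')$, and hence homotopic there. The projection formula gives $\tilde a|_{O'}=\pr_1^*a|_{O'}$. Since $H^*(N)=H^*(Z)$, the two classes agree on $N$.

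(2) Suppose that $P(x)=0$, and let $v=P(\tilde x)$. Then $v\in V$. We have $\delta\tilde x_j=0$ for all $j$, so $\delta v=0$ by Lemma \ref{leibniz}(1). Hence $e^*v=0$ by Lemma \ref{leibniz}(2). Since $e$ has degree one, $v=0$.

(3) Choose a simple factor of $G$ and a long simple root $\alpha_k$ of that factor. Let $Q=\sum_{j\leq l}n_{jl}\varpi_j\varpi_l$ be the Weyl invariant quadratic form on the coroot lattice of the factor, normalized by $Q(\alpha_k^\vee)=1$. Its coefficients are integers. Invariants of positive degree vanish in $H^*(G/B;\qq)$, and $H^*(G/B)$ is torsion-free, so $Q(x)=0$. By (2), $\sum n_{jl}\tilde x_j\tilde x_l=0$. For $S=\{\ell_k\}$ we have $\delta\tilde x_j=\varpi_j(\alpha_k^\vee)$, and $e$ has degree one. The index is therefore $Q(\alpha_k^\vee)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{main1} for flag manifolds}
By Propositions \ref{flag}(3) and \ref{generation}(1), $W$ is simply connected.

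By Lemma \ref{model}, $\pr_1|_\Sigma$ is homotopic to the projection $\Sigma\to L$. So Proposition \ref{flag}(1) gives condition (b) of Lemma \ref{integral}.

For a field $\ff$, let $R$ be the subalgebra generated by $I$ and by the classes $\tilde a$ with $\deg a<m$. Since $H^*(L)$ is generated in degrees less than $m$, the algebra $R$ maps onto $H^{\even}(\Sigma;\ff)$. Proposition \ref{generation}(2) gives (a).

Over $\qq$ the $x_j$ generate $H^*(L)$, so we may also take $R=\qq[\tilde x_j]+I$. Hence the $\tilde x_j$ generate $H^*(W;\qq)$. By Proposition \ref{flag}(2), the rule $x_j\mapsto\tilde x_j|_W$ defines a ring map as in (c). Lemma \ref{integral} completes the proof of Theorem \ref{main1}. \qed

\section{Diffeomorphism type}\label{sec:diffeo}

In this section $L=\CP^n$. With $u$ as in Proposition \ref{CP}, put $H_1=u$ and $H_2=h-u$.

\subsection{Chern classes of the capped filling}
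The classes $h_1,h_2$ generate $H^*(Z)$, so $I=h\cdot\zz[H_1,H_2]$. By \S\ref{sec:proj}, the classes $H_1,H_2$ generate $H^*(M)$, which is free of rank $\chi(Z)+\chi(W)=(n+1)^2$. Proposition \ref{CP} then gives
\begin{equation}\label{ringM}
H^*(M)=\zz[H_1,H_2]/(H_1^{n+1},H_2^{n+1})\cong H^*(X).
\end{equation}
This isomorphism commutes with restriction to $Z$. It preserves the orientation, because $H_1^nH_2^n=h\,H_1^{n-1}H_2^n$ can be integrated on $Z$.

\begin{lem}\label{chern}
If $n=2$, then \eqref{ringM} identifies $c_1(M)$ and $c_2(M)$ with $c_1(X)$ and $c_2(X)$.
\end{lem}
\begin{proof}
The Chern classes of $M$ and $X$ agree on $Z$. Restriction to $Z$ is injective on $H^2$, and its kernel on $H^4$ is spanned by $v=H_1^2-H_1H_2+H_2^2$. Hence
$$c_1(M)=3h,\qquad c_2(M)=c_2(X)+kv$$
for an integer $k$, where $c_2(X)=3H_1^2+9H_1H_2+3H_2^2$.

Chern numbers containing $c_1$ are computed on $Z$, so they agree for $M$ and $X$. By \eqref{ringM}, so do the Euler characteristic and the signature. The signature theorem
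$$45\,\mathrm{sign}=3c_2^2+14c_4-14c_1c_3+4c_1^2c_2-c_1^4$$
now shows that the numbers $c_2^2$ agree. Since $\int c_2(X)v=-3$ and $\int v^2=3$, we get $3k^2-6k=0$. Thus $k$ is $0$ or $2$.

By Wu's formula, $p_1$ modulo $3$ is determined by the Steenrod operation $P^1\colon H^4\to H^8$. This operation is determined by the ring \eqref{ringM}, which is generated in degree two. As $p_1=c_1^2-2c_2$, it follows that $3$ divides $k$. So $k=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
(1) By Theorem \ref{main1}, $W$ is simply connected and its homology is free and vanishes above degree $2n$. So $W$ has the homotopy type of a complex of dimension $2n$, and the map $W\to\CP^\infty$ classifying $u$ can be deformed into $\CP^n$. The resulting map is an isomorphism on cohomology, and hence a homotopy equivalence.

Since $W$ is simply connected and $2n\geq4$, the Whitney trick deforms a homotopy inverse to an embedding $\CP^n\to\mathrm{int}\,W$. Let $\nu$ be its normal bundle. The complement of an open tubular neighbourhood is simply connected, as are its two boundary components. By excision and duality it is an $h$-cobordism, of dimension $4n\geq8$. By the $h$-cobordism theorem \cite{Milnor}, $W$ is diffeomorphic to the disc bundle of $\nu$. Since $H^{2n}(\Sigma)=\zz/(n+1)$, the Euler number of $\nu$ is $\pm(n+1)$.

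(2) Let $\Lambda_1,\Lambda_2$ be the complex line bundles on $M$ with first Chern classes $H_1,H_2$, and put
$$\eta=[TM]+2-(n+1)\big([\Lambda_1]+[\Lambda_2]\big)\in K^0(M).$$
This class vanishes on $N$, because $N\subset X$. We claim that the real stable class underlying $\eta|_{\CP^n}$ is zero.

If $n=2$, this follows from Lemma \ref{chern}, since Chern classes detect $\widetilde K^0(\CP^2)$. In general $\eta|_W$ comes from the Thom space $W/\Sigma$ of $\nu$, which is $(2n-1)$-connected. The zero section $\CP^n\to W/\Sigma$ is therefore homotopic to a map $\CP^n\to S^{2n}$ of degree $\pm(n+1)$, followed by the inclusion of the bottom cell. So $\eta|_{\CP^n}$ is $n+1$ times a class pulled back from $S^{2n}$. If $n$ is odd, then $\widetilde{KO}(S^{2n})$ has order at most two and $n+1$ is even. This proves the claim.

On $\CP^n$ we have $\Lambda_1=\oO(1)$ and $\Lambda_2=\oO(-1)$. By the claim, $T\CP^n\oplus\nu$ is stably isomorphic as a real bundle to $T\CP^n\oplus T\CP^n$. Hence $\nu$ and $T\CP^n$ are stably isomorphic. Orient $\nu$ so that the Euler classes agree. The fibre of $BSO(2n)\to BSO$ is $(2n-1)$-connected with $\pi_{2n}=\zz$. Two lifts of one stable bundle over $\CP^n$ thus differ by a class $t\in H^{2n}(\CP^n)$, and their Euler classes differ by $\pm2t$. So $t=0$, and $\nu\cong T\CP^n\cong T^*\CP^n$ as real vector bundles. \qed

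\begin{rmk}
For even $n\geq4$, the same argument shows that $\eta|_{\CP^n}$ is pulled back from $S^{2n}$. Here $\widetilde{KO}(S^{2n})=\zz$ is detected by the top Pontryagin class. Hence $W$ is diffeomorphic to $D^*\CP^n$ as soon as $p_{n/2}(W)=\binom{2n+2}{n/2}u^n$. We do not know whether this always holds.
\end{rmk}

\end{document}
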